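# The Gromov–Witten theory of surfaces with a holomorphic two-form

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute all descendent Gromov–Witten invariants, in all genera and all nonzero curve classes, of every smooth complex projective surface with $p_g>0$. The answer is a closed formula in the cohomology ring and the Seiberg–Witten classes. We deduce the Virasoro conjecture for these surfaces. We also prove Lee's spin Gromov–Witten/Hurwitz correspondence for all spin curves, and the Kiem–Li conjecture reducing minimal surfaces of general type with $p_g>0$ to spin curves. Canonical divisors may be singular and nonreduced.

## 1. Introduction

### 1.1 Previous results

A holomorphic two-form on a projective surface localizes its Gromov–Witten theory to the divisor $D$ of the form [LP1, KL1, KL2]. If $D$ is smooth, its normal bundle is a theta characteristic, and one obtains the local invariants of a spin curve $(C,\theta)$. Three problems arise.

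1. **Spin curves.** Maulik and Pandharipande [MP] conjectured the stationary invariants in degrees 1 and 2. Kiem–Li [KL1] and Lee [L1] proved their formulas. Lee [L2] conjectured a spin Gromov–Witten/Hurwitz correspondence in all degrees. Giacchetto, Kramer, Lewański and Sauvaget [GKLS] proved it for $(\mathbb P^1,\mathcal O(-1))$ and reduced the general case to a conjectural degeneration formula. In [ABDKS] the stationary classes of $(\mathbb P^1,\mathcal O(-1))$ were identified with polynomials in kappa classes. This spin curve describes a blow-up, whereas minimal surfaces require positive genus.

2. **Singular canonical divisors.** Kiem and Li [KL1, Conjecture 1.2], following [MP], conjectured that every minimal surface of general type with $p_g>0$ has the invariants of a spin curve. This is known when there is a smooth canonical divisor [LP1]. It was announced in [KL1] for a wider class, including surfaces with a reduced canonical divisor.

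3. **Virasoro constraints.** These are known for semisimple targets [Gi, T] and curves [OP], and they pass to toric bundles [CGT]. Guo, Wu and You [GWY] recently proved them for Enriques surfaces and showed that they are compatible with certain degenerations. A proof for complete intersections has been announced by OpenAI (see [GWY]).

We solve the first two problems, and the third for all surfaces with $p_g>0$.

### 1.2 Results

For a smooth projective surface $X$ with canonical class $K$, put
$$Z_X=\exp\sum_{\beta\ne0}\sum_{g,n}\frac{\hbar^{g-1}q^\beta}{n!}\int_{[\overline M_{g,n}(X,\beta)]^{\rm vir}}\prod_{i=1}^n\sum_k\psi_i^k\,\mathrm{ev}_i^*t_k .$$
Here $\beta\in H_2(X,\mathbb Z)$, and $t_k$ is a general element of $H^*(X)$, with odd coordinates on odd classes. Let $x_k$ be its component in $H^0$. We write $Z_X^0$ for the analogous series with $\beta=0$.

We need some universal series in variables $t_0,t_1,\dots$. Set $\varepsilon^2=-\hbar/4$. Define $u$, the Itzykson–Zuber variables $I_k$, and $y(\zeta)$ by
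$$u=\sum_k t_k\frac{u^k}{k!},\qquad I_k=\sum_l t_{k+l}\frac{u^l}{l!},\qquad y=\zeta-\sum_{k\ge1}\frac{I_k\,\zeta^{2k-1}}{(2k-1)!!}=\sum_{k\ge1}y_k\zeta^{2k-1}.$$
Put $\eta_k=\sum_{l=1}^k\frac2{2l-1}$ and $y^\sharp=\sum_k(\eta_k-2)y_k\zeta^{2k-1}$. Define $\zeta_s$ by $y(\zeta_s)=\varepsilon s$. For integers $j\ge1$ set
$$\Phi_j=ju+\frac12\int_0^j(\zeta_s^2-\varepsilon^2s^2)\,ds,$$
$$A_j=\frac{2^{j-1}}{\hbar^j\,j!^2}\,\frac{(\varepsilon j/\zeta_j)^{2j+1}}{y'(\zeta_j)}\exp\Bigl(\frac{y^\sharp(\zeta_j)}\varepsilon+\sum_{g\ge1}\frac{B_{2g}\,\varepsilon^{2g-1}}{g(2g-1)}\,[y^{1-2g}]_+(\zeta_j)\Bigr).$$
The $B_{2g}$ are Bernoulli numbers, and $[\ ]_+$ keeps the nonnegative powers of $\zeta$. Each coefficient of these series is a Laurent polynomial in $\hbar$.

For a sequence $\boldsymbol\beta=(\beta_1,\beta_2,\dots)$ of curve classes, almost all zero, put
$$T_{\boldsymbol\beta}=\exp\Bigl(\sum_j\int_{\beta_j}\Phi_j(t)\Bigr)\ \prod_jA_j^{-\beta_j^2}\ \prod_{i<j}\Bigl(\frac{\zeta_i+\zeta_j}{\zeta_i-\zeta_j}\Bigr)^{2\beta_i\cdot\beta_j}.$$
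Here $\Phi_j(t)$ is evaluated in the ring $H^*(X)$, while $A_j$ and $\zeta_j$ are evaluated at $x$.

Now suppose $p_g(X)>0$. Let $\chi=\chi(\mathcal O_X)$, and let $E_i$ be the total exceptional classes over the minimal model. Define
$$\sum_\beta SW(\beta)e^\beta=S\cdot\prod_i(1+e^{E_i}),$$
where $S$ depends on the minimal model:

- $S=1$ for K3 and abelian surfaces.
- $S=(1-e^F)^{\chi+2g_0-2}\prod_i(1+e^{F_i}+\dots+e^{(m_i-1)F_i})$ for a properly elliptic surface over a curve of genus $g_0$, with fibre $F$ and multiple fibres $m_iF_i$.
- $S=1+(-1)^\chi e^{K_{\min}}$ for a surface of general type.

These are the Seiberg–Witten invariants of $X$ [FM], but we use the formulas only as a definition.

**Theorem A.** *For every smooth projective surface with $p_g>0$,*
$$Z_X=\sum_{\boldsymbol\beta}\ T_{\boldsymbol\beta}\prod_{j\ge1}SW(\beta_j)\,q^{j\beta_j}.$$

**Theorem B.** *The Virasoro conjecture holds for every smooth projective surface with $p_g>0$.*

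For a strict partition $\lambda$, viewed as a finite set of positive integers, put
$$W_\lambda=\prod_{j\in\lambda}A_j\prod_{i<j\in\lambda}\Bigl(\frac{\zeta_i-\zeta_j}{\zeta_i+\zeta_j}\Bigr)^2 .$$

**Theorem C.** *The local theory of a spin curve $(C,\theta)$ of genus $h$ and parity $p\equiv h^0(\theta)$ is*
$$Z_{C,\theta}=\sum_{\lambda\text{ strict}}(-1)^{p\,\ell(\lambda)}q^{|\lambda|}\,W_\lambda(x)^{1-h}\exp\sum_{j\in\lambda}\int_C\Phi_j(t).\tag{1.1}$$

Let $w_\lambda$ be the value of $W_\lambda$ at $t=0$, $\hbar=1$. The stationary invariants, for possibly disconnected domains without contracted connected components, are therefore
$$\Bigl\langle\prod_i\tau_{k_i}(\mathrm{pt})\Bigr\rangle^\bullet_d=\sum_{|\lambda|=d}(-1)^{p\,\ell(\lambda)}w_\lambda^{1-h}\prod_i\frac{k_i!}{(-2)^{k_i}(2k_i+1)!}\sum_{j\in\lambda}j^{2k_i+1}.\tag{1.2}$$
By Gunningham's character formula [Gu], the right side is the spin Hurwitz number with completed cycles. So (1.2) is Lee's conjecture.

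**Theorem D.** *Let $X$ be minimal of general type with $p_g>0$. There are a spin curve $(C,\theta)$ of genus $K^2+1$ and parity $\chi$, and a continuous map $\iota:C\to X$ with $\iota_*[C]=K$, such that $Z_X(t;q)=Z_{C,\theta}(\iota^*t;q^K)$.*

This is the Kiem–Li conjecture, with the homomorphism $\iota^*$, which depends on choices.

As an example of the formula, an exceptional class $E$ has $\langle\tau_2(1)\rangle_{1,E}=1/24$ and $\langle\tau_3(1)\rangle_{2,E}=13/2880$. Both values agree with torus localization.

### 1.3 Inputs and method

Besides standard foundations, we use three results.

- **(I1)** Formula (1.2) holds for $(\mathbb P^1,\mathcal O(-1))$ [GKLS].
- **(I2)** The Virasoro conjecture holds for $\mathbb P^2$ and its one-point blow-up $\mathbb F_1$ [Gi].
- **(I3)** If $g\ge1$, $\sum k_i=g-2+n$, and at most one $k_i$ is zero, then [GP, Gi]
$$\int_{\overline M_{g,n}}\lambda_g\lambda_{g-1}\prod\psi_i^{k_i}=\frac{(2g+n-3)!\,|B_{2g}|}{2^{2g-1}(2g)!\prod(2k_i-1)!!}.$$
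The case with one zero follows from the usual statement by the string equation.

There are two main geometric steps. Section 3 shows that the germ of a surface along a numerically connected canonical divisor always deforms to a germ with smooth divisor. Deforming the germ is an idea of Kiem and Li; a dimension count lets us treat nonreduced divisors.

Section 4 proves the spin degeneration formula. We write the local class as the Euler class of an orthogonal bundle supported on the ramification locus. Only its orientation is global, and even contact orders cancel because regluing reverses that orientation. This builds on [Mu, PV], on the real obstruction bundle of [LP2], and on the cancellation for Hurwitz numbers in [LP3].

Section 6 adapts the degeneration scheme of [OP], and trades odd classes for diagonals as in [ABPZ].

## 2. Local invariants

A *germ* consists of a complex surface $U$, a holomorphic two-form $\Omega$ with compact divisor $D$, and a holomorphic map $z:U\to\mathbb P^1$ that is finite on $D$. We shrink $U$ freely and assume that it retracts onto $D$.

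We recall the construction of [KL1, §§2–3]. For $0\neq\beta\in H_2(D,\mathbb Z)$ let $Y=\overline M_{g,n}(U,\beta)$. At $f:\Sigma\to U$, the map
$$H^1(f^*T_U)\to H^1(\omega_\Sigma)=\mathbb C,\qquad v\mapsto\Omega(v,df),$$
defines a cosection $\sigma$ of the obstruction sheaf. It vanishes exactly on the compact locus $M=\overline M_{g,n}(D,\beta)$.

Near $M$, the map $z$ provides a polarization of the universal curve. Hence there is a vector bundle $E$ surjecting onto the obstruction sheaf, with a virtual normal cone in $E$. This cone lies in $\ker\sigma$. A Hermitian metric gives an antilinear isomorphism $\dagger$ between $E^\vee$ and $E$. Intersecting the cone with the section $-\sigma^\dagger$ defines
$$[M]^{\rm loc}\in H_*(M,\mathbb Q).$$
Only normal cones and topological intersections are involved, so the construction applies to analytic $U$. See [P] for virtual classes in that setting.

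Integrating descendents defines a partition function $Z_U$, which is multiplicative over the connected components of $D$. If $U$ is the germ of a projective surface $X$ along the divisor of a two-form, then $Z_X=Z_U$ [KL1, KL2]. In such identities we push curve classes forward and pull cohomology classes back.

A *deformation* of a germ is a holomorphic submersion $\mathcal U\to B$ over a disc, with extensions of $z$ and of $\Omega$ as a relative form, whose divisor is finite over $\mathbb P^1\times B$. After shrinking, $\mathcal U$ is diffeomorphic to $U_0\times B$. This gives a continuous map $D_b\to U_0\simeq D_0$, which takes $[D_b]$ to $[D_0]$.

The periods of $\Omega$ may vary in a deformation, so we need an extension of the usual invariance statement.

**Lemma 2.1.** *In any deformation of germs, $Z_{U_0}=Z_{U_b}$.*

*Proof.* Fix $\beta$. Let $\mathcal Y\to B$ parametrize stable maps of class $\beta$ to the fibres, and consider the holomorphic function $\Pi(b)=\int_\beta\Omega_b$. Locally $\mathcal Y$ is the zero locus of a Kuranishi map $s$ on a manifold $\mathcal A$ smooth over $B$. We claim that, after scaling $\sigma$ by a universal nonzero constant, every arc in $\mathcal A$ with parameter $\xi$ satisfies
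$$s=\xi^ke+O(\xi^{k+1}),\ k\geq1\quad\Longrightarrow\quad\Pi=\xi^k\sigma(e)+O(\xi^{k+1}).\tag{2.1}$$

The arc gives a stable map modulo $\xi^k$, and $e$ represents the obstruction to extending it. Extend its domain to a family $\Sigma_\xi$. Cover $\Sigma_0$ by two Stein sets: a union of discs, one in each component, and the complement of smaller discs. On each set the map extends to a holomorphic family of maps to $U_{b(\xi)}$. On the overlapping annuli the two extensions differ by $\xi^kv+O(\xi^{k+1})$, where the cocycle $v$ represents the obstruction.

Join the pieces by thin cylinders. The result is a cycle of class $\beta$, and $\Omega$ vanishes on its holomorphic pieces. The cylinders contribute $\pm\xi^k\oint\Omega(v,df)+O(\xi^{k+1})$. This proves (2.1).

Extend $\sigma$ to $\mathcal A$. Applying (2.1) on the normalized blow-up of the ideal $(s)$ gives $\Pi-\sigma(s)=o(|s|)$ near $\mathcal Y$.

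Now deform $\mathcal Y\to B$ to its intrinsic normal cone $\mathfrak c$. The deformation space has fibre $B$ over $\nu\ne0$ and fibre $\mathfrak c$ over $\nu=0$. Its charts are the closures of $\{\nu e=s,\ \nu\ne0\}$. By our estimate, $\Pi/\nu$ extends continuously, with value $\sigma$ on $\mathfrak c$.

Let $\Gamma$ be a path in $\{\operatorname{Re}\Pi\ge0\}$, and let $\nu\to0$ through positive reals. Specialization in Borel–Moore homology gives a map
$$H_0(\Gamma)\to H_0^{BM}\bigl(\mathfrak c|_\Gamma\cap\{\operatorname{Re}\sigma\ge0\}\bigr),$$
which sends $b$ to the intrinsic normal cone of $Y_b$. The section $-\sigma^\dagger$ meets $\{\operatorname{Re}\sigma\ge0\}$ only over the zero locus of the cosection. So the local classes at the two ends of $\Gamma$ are homologous in that compact locus.

If $\Pi\equiv0$, this proves the lemma for $\beta$. Otherwise, $Y_b$ is empty whenever $\Pi(b)\ne0$, and every zero of $\Pi$ is joined to such a point by a path as above. In that case all invariants of class $\beta$ vanish in every fibre. ∎

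Let $N$ be a line bundle on a smooth curve $C$ with $N^m\cong K_C$ and $m\ge2$. Its total space has a tautological one-form, locally $w^m\alpha$. Let $\Omega_N=w^{m-1}dw\wedge\alpha$. For $N=\theta$ and $m=2$, this germ defines $Z_{C,\theta}$.

Here $M=\overline M_{g,n}(C,d)$. Locally on $M$ write $R\pi_*f^*N=[\delta:E_0\to E_1]$, so that $Y=\{\delta x=0\}\subset E_0$.

**Lemma 2.2.** *Suppose that, locally on $M$, the restriction of $\sigma$ to $E_1$ extends to a polynomial map $a:E_0\to E_1^\vee$ with $a(x)(\delta x)=0$. Then $[M]^{\rm loc}$ is the virtual pullback of $[M]^{\rm vir}$ along $Y\to M$, localized by $a$.*

*If $E_\bullet$ and $a$ exist globally, this class is obtained by pulling $[M]^{\rm vir}$ back to $E_0$ and capping with the Euler class of $E_1$, localized by the section $\delta x+a(x)^\dagger$.*

*Proof.* The obstruction theories give an extension of vector bundle stacks $\mathfrak E_{Y/M}\to\mathfrak E_Y\to\mathfrak E_M$. Pull it back by multiplication by $\nu\in\mathbb A^1$ on $\mathfrak E_M$. The resulting family maps to $\mathfrak E_Y$, so it carries the cosection $\sigma$. At $\nu=0$ the extension splits and the cosection is $(a,0)$. Its zero locus is $M$ for every $\nu$.

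The proof of functoriality of virtual classes [KKP, Ma] embeds a cone in this family. It is the normal cone of $Y\times\mathbb A^1$ in the deformation of $M$ to its intrinsic cone $\mathfrak c_M$. Inside it, $\mathfrak c_Y$ is rationally equivalent to $\mathfrak c_{Y/\mathfrak c_M}$. We check that this cone lies in the kernel of the cosection.

For $\nu\ne0$ this is the statement for $Y$. At $\nu=0$, write $M=\{s=0\}$ locally. The deformation space satisfies $\nu v=s$, and $Y\times\mathbb A^1$ is cut out by $(v,\delta x)$. By hypothesis $a(x)(\delta x)$ lies in the ideal $(s)=(\nu v)$. So on the cone the linear function $a$ is divisible by $\nu$, as required.

We may therefore compute $[M]^{\rm loc}$ at $\nu=0$. There we obtain the localized virtual pullback of $[\mathfrak c_M]$ along $Y\to\mathfrak E_M$. Since $[\mathfrak c_M]$ is rationally equivalent to the flat pullback of $[M]^{\rm vir}$, the first claim follows.

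Over any cycle in $M$, the normal cone of $\{\delta x=0\}$ is the limit of the graphs of $r\,\delta x$ as $r\to+\infty$. All these graphs lie in $\ker a$. Intersecting with $-a^\dagger$ gives the second claim. ∎

## 3. Smoothing the canonical divisor

Call $D$ *numerically connected* if $D_1\cdot D_2>0$ whenever $D=D_1+D_2$ with both summands effective and nonzero. This property persists in small deformations. Indeed, after a finite base change, a decomposition of a general fibre spreads out to Cartier divisors on $\mathcal U$ that are flat over $B$, and intersection numbers are constant.

**Proposition 3.1.** *Let $(U,\Omega,z)$ be a germ for which $z$ is a submersion.*

*(a) If $D$ is numerically connected and nonreduced, there is a deformation in which $z$ remains a submersion and the degree of $D_{\rm red}\to\mathbb P^1$ increases.*

*(b) If $D=(m-1)D_{\rm red}$, two successive deformations take the germ to some $(N,\Omega_N)$ with $N^m\cong K_C$. The pair $(C,N)$ is a smoothing of $D_{\rm red}$ with its normal bundle.*

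*Proof.* Regard $\Omega$ as a family of one-forms on the fibres of $z$, with values in $K_{\mathbb P^1}$. We use the following normal form.

> A holomorphic deformation of the germ $d(w^{k+1})$, $k\ge1$, can be written uniquely as $d(\tilde w^{k+1}+c_{k-1}\tilde w^{k-1}+\dots+c_1\tilde w)$. Here $\tilde w$ is a fibre coordinate deforming $w$, and the $c_i$ are functions of the parameters vanishing at the origin.

Existence is the versal deformation of the $A_k$ singularity. Uniqueness follows order by order in the parameters, because $(k+1)w^k\dot w+\sum_{i<k}\dot c_iw^i=0$ forces $\dot w=0$ and $\dot c_i=0$.

We record two consequences. The derivative of $(c_i)$ is given by the first-order deformation of the form modulo $w^{k-1}$. And the deformed form has a single zero if and only if all $c_i$ vanish, since the zeros sum to $0$.

Call a point of $\mathbb P^1$ *special* if $D_{\rm red}$ is not étale over it. There are finitely many special points.

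(a) Put $D'=D-D_{\rm red}$, and consider the vector bundle $\mathcal N=z_*(K_U|_{D'})$, of rank $r$ say. Cover $\mathbb P^1$ by finitely many small discs $B_\alpha$ whose overlaps contain no special point. Over each disc, lift a basis of $\mathcal N$ to two-forms $\Omega_{\alpha,1},\dots,\Omega_{\alpha,r}$ defined near $D$. The forms
$$\Omega+\sum_iv_i\,\Omega_{\alpha,i}$$
extend our family of curves with one-forms from $B_\alpha$ to $B_\alpha\times(\mathbb C^r,0)$.

Over a nonspecial point, collect the coefficients $c_i$ at all points of $D$ in the fibre. There are $r$ of them, and they vanish along $v=0$. Their derivative in $v$ is invertible by the choice of the $\Omega_{\alpha,i}$. So $(z,c)$ is a coordinate system on the base, and $(z,c,\tilde w)$ is one on the total space.

It follows that over each overlap there is a unique isomorphism between the germs of the two extended families that preserves $z$ and the forms and is the identity over $v=0$. Uniqueness gives the cocycle condition. After shrinking, the pieces glue to a complex manifold $\mathcal P\to\mathbb P^1$ carrying a family of curves with $K_{\mathbb P^1}$-valued one-forms. The section $v=0$ has normal bundle $\mathcal N$, and the family over it is $(U,\Omega)$.

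Since $K_U\cong\mathcal O(D)$, Riemann–Roch and numerical connectedness give
$$\chi(\mathcal N)=D\cdot D'-\tfrac12D'\cdot(D'+D)=\tfrac12\,D'\cdot D_{\rm red}>0.$$
The space of nearby sections of $\mathcal P$ is the zero locus of a holomorphic map from a neighbourhood of $0\in H^0(\mathcal N)$ to $H^1(\mathcal N)$ [Na]. It therefore has positive dimension. Pull the family back along a nonconstant arc of sections. This is a deformation of the germ, smooth over $\mathbb P^1\times B$.

For a nonzero section, some $c_i$ is nonzero over a general point of $\mathbb P^1$. So a multiple zero splits, and the degree of $D_{\rm red}$ increases.

(b) Near each singular point of $D_{\rm red}$, write $\Omega=f^{m-1}\Omega_0$ with $f$ reduced and $\Omega_0$ nowhere zero. Deform it to $(f-b)^{m-1}\Omega_0$, and use the constant deformation elsewhere. Over nonspecial points the zeros do not split, so all $c_i$ vanish. The local deformations are thus uniquely trivial over the overlaps, and they glue.

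For small $b\neq0$ the divisor is $(m-1)C$ with $C$ smooth. Finally, deform to the normal cone of $C$ with parameter $b'$. The form $\Omega/b'^{\,m}$ extends, with limit $\Omega_N$. ∎

For a projective surface $X$ and a canonical divisor $D$, a general very ample pencil provides a suitable $z$. Its base points and critical points avoid $D$, and no member contains a component of $D$.

**Proof of Theorem D.** Canonical divisors of minimal surfaces of general type are numerically connected [BHPV, VII.6]. The degree of $D\to\mathbb P^1$ is constant in deformations. So finitely many applications of Proposition 3.1(a) make $D$ reduced. Then (b) gives a spin curve $(C,\theta)$. It is connected and has genus $K^2+1$. Lemma 2.1 supplies $\iota$ and the equality of partition functions.

It remains to find the parity. In each deformation, $K_U|_D$ is a square root of $\omega_D$. By duality, $z_*(K_U|_D)$ is a vector bundle with a nondegenerate $K_{\mathbb P^1}$-valued quadratic form. By [Mu], its $h^0$ is constant modulo 2.

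On $X$, the sequence $0\to\mathcal O\to K\to K|_D\to0$ gives
$$h^0(K|_D)=p_g-1+\dim\ker\bigl(\Omega:H^1(\mathcal O)\to H^1(K)\bigr).$$
The last map is skew under Serre duality, so it has even rank. Hence $h^0(K|_D)\equiv\chi\pmod2$. ∎

## 4. The spin degeneration formula

### 4.1 Moduli spaces

Fix $d\ge1$ and put $r=2\cdot d!$. A *target* is a twisted nodal curve $\mathcal C$ with some marked *relative points*, together with a square root $\theta$ of $\omega_{\mathcal C}^{\log}$. We require that every node and relative point have stabilizer $\mu_r$, acting on $\theta$ by the character of order two. On a smooth target, $\theta$ amounts to a theta characteristic on the coarse curve: twist by $r/2$ times the reduced relative points.

An *expansion* of $\mathcal C$ inserts chains of twisted rational curves, independently at each node and relative point. We pull $\theta$ back to it.

Let $M(\mathcal C)$ parametrize representable stable maps $f$ of degree $d$ from twisted curves $\Sigma$ to expansions of $\mathcal C$, étale over all nodes and relative points. The curve $\Sigma$ has $n$ further untwisted markings. It may be disconnected, but has no contracted connected component.

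This is the Abramovich–Fantechi form [AF] of Li's space [Li], with constant twisting index $r$. For fixed discrete data it is proper. It has a perfect obstruction theory relative to the stack of expansions. This theory is given by the cotangent complex of the pointed map $f$, which is acyclic over the nodes and relative points. The same holds in families.

A point of $\Sigma$ with coarse contact order $c$ has stabilizer $\mu_{r/c}\subset\mu_r$. This group acts nontrivially on $f^*\theta$ exactly when $c$ is odd.

### 4.2 An orthogonal bundle

Put $L=f^*\theta$ and $L'=\omega_\Sigma^{\log}\otimes L^{-1}$, with poles over the relative points only. The differential of $f$ gives a map $\varphi:L\to L'$. It is an isomorphism over the nodes and relative points of the expansion. Let $P=[L\to L']$, in degrees $-1,0$, and set
$$V=R\pi_*P.$$

A section of $L$ killed by $\varphi$ vanishes on the noncontracted components. It then vanishes everywhere, because $L$ is trivial on contracted subcurves. Hence $\mathbb H^{-1}(P)=0$.

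The product $L\otimes L'\to\omega_\Sigma^{\log}$ gives a symmetric pairing on $P$. Since $P$ is acyclic near the poles, Serre duality makes $V$ self-dual. So $V$ is a vector bundle with a nondegenerate quadratic form. Its rank is $\operatorname{vdim}M(\mathcal C)-n$. *The bundle and its form depend only on a neighbourhood of the zero locus of $\varphi$.*

Assume now that all contact orders at the relative points are odd. Then $H^i(L')$ is dual to $H^{1-i}(L)$. At each point of $M(\mathcal C)$ we have an exact sequence
$$0\to H^0(L)\to H^0(L')\xrightarrow{\rho}V\xrightarrow{\kappa}H^1(L)\to H^1(L')\to0,\qquad(\rho s,v)=\langle s,\kappa v\rangle.\tag{4.1}$$
Thus $\Lambda=\operatorname{im}\rho$ is isotropic of half the dimension.

Let $V_{\mathbb R}\subset V$ be a maximal positive definite real subbundle. It is unique up to isotopy, and it projects isomorphically onto $V/\Lambda$ at each point. **Orient $V_{\mathbb R}$ by $(-1)^{h^0(L)}$ times the complex orientation of $V/\Lambda$.**

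**Lemma 4.1.** *This orientation is continuous, also in families of targets. For a smooth target without relative points, $[M]^{\rm loc}=e(V_{\mathbb R})\cap[M]^{\rm vir}$.*

*Proof.* The map $L^2\to\omega_\Sigma^{\log}$ induces $\operatorname{Sym}^2R\pi_*L\to\mathcal O[-1]$. Locally we can represent this by a chain map on a resolution $[\delta:E_0\to E_1]$ of $R\pi_*L$. Such a chain map is a linear map $a:E_0\to E_1^\vee$ with $a(x)(\delta x)=0$. On the ordinary space of stable maps it exists globally, for a sufficiently negative resolution [PV, §4].

The map $(\delta,a)$ embeds $E_0$ as an isotropic subbundle of $E_1\oplus E_1^\vee$. Taking the cone of $R\pi_*\varphi$ gives $V\cong E_0^\perp/E_0$, compatibly with $\rho$ and $\kappa$. The induced quadratic form satisfies the identity in (4.1). The forms satisfying that identity are all nondegenerate, all make $\Lambda$ isotropic, and form a convex set. So we may use the induced form.

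The real-linear map $\xi(x)=\delta x+a(x)^\dagger$ is injective, because its two summands are orthogonal. Moreover,
$$\xi(E_0)^\perp=\{e\in E_1:(e,e^\dagger)\in E_0^\perp\}.$$
The map $e\mapsto(e,e^\dagger)$ identifies this bundle with a choice of $V_{\mathbb R}$. It gets a continuous orientation from the complex orientations of $E_0$ and $E_1$.

To compute that orientation at a point, scale $a$ towards zero. The space $\xi(E_0)^\perp$ tends to the orthogonal complement of $\delta E_0\oplus a(\ker\delta)^\dagger$. This is a complex subspace, and it maps isomorphically onto $\operatorname{im}\kappa=V/\Lambda$. Since $\xi$ is antilinear on $\ker\delta=H^0(L)$, the orientation is $(-1)^{h^0(L)}$ times the complex one. This proves continuity.

Finally, $a$ is the restricted cosection of Lemma 2.2, up to a nonzero constant. The Euler class of $E_1$ localized by $\xi$ is the Thom class of $E_0$ times $e(\operatorname{coker}\xi)$. This proves the second claim. ∎

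### 4.3 Gluing

Let $R=\mathbb Q(\hbar)[[x_k,p_{kl}]]$. The insertion $\tau_{k,l}(\Delta)$ adds two markings $i,j$. Its class is $\psi_i^k\psi_j^l$ times the divisor class where the two markings have the same image in the expansion.

For a smooth target, and partitions $\mu^1,\mu^2,\dots$ of $d$ into odd parts at its relative points, define
$$\Bigl\langle\mu^1,\mu^2,\dots\Big|\prod\tau_{k_i}\Bigr\rangle=\sum\hbar^{\operatorname{rk}V/2}\int_{[M(\mathcal C)]^{\rm vir}}e(V_{\mathbb R})\prod\tau_{k_i}(\mathrm{pt})\,\exp\Bigl(\sum x_k\tau_k(1)+\sum p_{kl}\tau_{k,l}(\Delta)\Bigr).$$
The sum is over the genus of the domain, and the value lies in $R$. These brackets are deformation invariant. The moduli space of pointed spin curves of given genus and parity is connected, so they depend on the target only through its genus and parity.

Put $\mathfrak z(\mu)=|\operatorname{Aut}\mu|\prod\mu_i$.

**Theorem 4.2.** *Join smooth targets $\mathcal C_1,\mathcal C_2$ at one or two pairs of relative points, and let $\mathcal C$ be a smoothing. Its parity is the sum of their parities.*

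*A bracket of $\mathcal C$ is the product of brackets of $\mathcal C_1$ and $\mathcal C_2$, summed at each node over partitions $\mu$ of $d$ into odd parts with weight $\mathfrak z(\mu)$. The stationary insertions may be divided between the two sides in any fixed way.*

*Proof.* The square roots glue at the nodes. They extend to the smoothing, which is locally $[\{xy=b\}/\mu_r]$. Lemma 4.1, applied to the identity map, shows that parity is constant in this family. On the central fibre it is the sum of the two parities.

Specialize the integral to the central fibre, using Lemma 4.1. At each node, the stack of expansions has charts $b=b_0\cdots b_k$. Its central fibre is therefore reduced. The normalization chooses a node in each inserted chain, and is the product of the stacks of expansions of $\mathcal C_1$ and $\mathcal C_2$.

Virtual pullback commutes with proper pushforward. So, as in [AF, §5], we may integrate over the stack $M^{\rm spl}$ of maps with such a choice. Cutting at the chosen nodes gives
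$$M^{\rm spl}\to M(\mathcal C_1)\times M(\mathcal C_2).$$
The fibre of a map over a relative point is a $\mu_r$-set with $d$ elements, whose orbit sizes are the contact orders. A gluing is an equivariant bijection between two such sets. So over the locus of matching profiles $\mu$, the cutting map is finite étale of degree $\mathfrak z(\mu)$ for each node.

The obstruction theory and the orthogonal bundle come from complexes that are acyclic near the cuts. Hence the virtual class and $V=V_1\oplus V_2$ are pulled back from the product. So are the insertions. A diagonal class vanishes when its markings lie on different sides, so the exponential factorizes.

If all contact orders at the cuts are odd, then (4.1) splits as a direct sum and the orientation is the product orientation. These terms give the stated formula.

Now suppose that a node of $\Sigma$ over a cut has even contact order $c$. The group $\mu_r/\mu_{r/c}$ acts freely on the gluings at this node. Its generator changes the gluing of $L$ by $-1$. We claim that this reverses the orientation of $V_{\mathbb R}$. The orientations then sum to zero on each fibre of the cutting map, so these terms vanish.

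Normalize $\Sigma$ at this node, and let $\tilde L,\tilde L'$ be the pullbacks. Let $Q\cong\mathbb C^2$ be the sum of the fibres of $\tilde L$ at the two branches. We identify it with the corresponding space for $\tilde L'$ by $\varphi$. Residues give $Q$ a nondegenerate quadratic form. Its two isotropic lines $Q_\pm$ describe the two gluings $L_\pm$.

Let $J\subset J'\subset Q$ be the images of $H^0(\tilde L)$ and $H^0(\tilde L')$. Serre duality gives $J'=J^\perp$, so $J$ is isotropic. Also $H^0(\tilde L')/H^0(\tilde L)$ embeds in $V$. There are two cases.

- If $J=J'$ is a line, say $Q_+$, then $h^0(L_+)=h^0(L_-)+1$. Moreover $H^0(L'_+)=H^0(L'_-)+H^0(\tilde L)$, so $\Lambda_+=\Lambda_-$.
- If $J=0$ and $J'=Q$, then $h^0(L_+)=h^0(L_-)$. The spaces $\Lambda_\pm$ are distinct hyperplanes in $H^0(\tilde L')/H^0(\tilde L)$. Maximal isotropic subspaces meeting in codimension one lie in opposite families, so they induce opposite orientations.

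In both cases the orientation is reversed. ∎

## 5. Virasoro constraints and the exceptional curve

Let $\gamma_a\in H^{p_a,q_a}(X)$ be a basis, and let $\sum\gamma_a\otimes\gamma^a$ be the diagonal class. Put $b_a=p_a-\frac12$ and $[s]^k_i=e_{k+1-i}(s,s+1,\dots,s+k)$. Let $\tilde t_m=t_m-\delta_{m1}\cdot1$. Write $\partial_m(\gamma)$ for the derivative inserting $\tau_m(\gamma)$, taken to be zero for $m<0$. For $k\ge-1$, the Virasoro operators [Ge] are, with Koszul signs,
$$\begin{aligned}L_k={}&\sum[b_a+m]^k_i\,\tilde t^a_m\,\partial_{m+k-i}(c_1^i\gamma_a)\\&+\frac\hbar2\sum(-1)^{m+1}[-b_a-m]^k_i\,\partial_m(\gamma_a)\,\partial_{k-1-m-i}(c_1^i\gamma^a)\\&+\frac1{2\hbar}\int_Xc_1^{k+1}t_0^2+\frac{\delta_{k0}}{48}\int_X(c_2-2c_1^2).\end{aligned}$$
The conjecture states that $L_k(Z_X^0Z_X)=0$.

**Proposition 5.1.** *Let $X$ be any smooth projective surface. If each $\beta_j$ has type $(1,1)$ and satisfies $\beta_j^2=K\cdot\beta_j$, then $L_k(Z^0_XT_{\boldsymbol\beta})=0$ for all $k\ge-1$.*

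*Proof.* Write $T=T_{\boldsymbol\beta}$ and $\mathcal E_k=(Z^0T)^{-1}L_k(Z^0T)$.

**Step 1: reduction to $\mathbb F_1$.** The degree zero virtual class is $e(\mathbb E^\vee\boxtimes T_X)$, where $\mathbb E$ is the Hodge bundle. Hence
$$\log Z^0=\int_X\bigl(\hbar^{-1}f_0(t)+Kf_1(t)+K^2f_2(t)+c_2f_3(t)\bigr)$$
for universal series $f_i$. The series $f_0$ is the genus zero potential of a point, and is divisible by $t_0^3$. The series $f_1$ generates the integrals (I3), with weight $\hbar^{g-1}$.

Thus $\log(Z^0T)$ is the integral over $X$ of a universal series in $t,K,c_2,\beta_j$. Decompose $t=t^{(0)}+t^{(1)}+t^{(2)}$ by the first Hodge index. Then $\mathcal E_k$ is the integral of a universal series in $t^{(p)},K,c_2,\beta_j$. This is immediate for first derivatives, and for products of two first derivatives contracted by the diagonal. The contracted second derivative produces the numbers $\chi(\Omega_X^p)$, which are universal combinations of $K^2$ and $c_2$.

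Only terms of first Hodge index two survive integration. Using $K\cdot\beta_j=\beta_j^2$, the integrand is a combination of
$$t_l^{(2)},\quad t_l^{(1)}t_m^{(1)},\quad Kt_l^{(1)},\quad K^2,\quad c_2;\qquad\beta_jt_l^{(1)},\quad\beta_j^2,\quad\beta_i\beta_j,$$
with universal series in $t^{(0)}$ as coefficients.

The degree zero part of (I2) forces the first five kinds of coefficients to vanish. Here we use that $(K^2,c_2)=(9,3)$ and $(8,4)$ are linearly independent. The remaining coefficients vanish once the proposition is known for $X=\mathbb F_1$ with all $\beta_j\in\{0,E\}$, where $E$ is the exceptional curve. We now assume this case.

**Step 2: reduction to $x_0=0$.** The vector field $\mathfrak s=\partial/\partial t_0-\sum t_{m+1}\partial/\partial t_m$ satisfies $\mathfrak su=1$ and $\mathfrak sI_k=0$ for $k\geq1$. So it kills $\zeta_j$ and $A_j$, and $\mathfrak s\Phi_j=j$. Constants integrate to zero over $\beta_j$, so $\mathcal E_{-1}=0$.

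Since $[L_{-1},L_k]$ is proportional to $L_{k-1}$, we may assume inductively that $\mathcal E_k$ is killed by the string vector field. It then suffices to prove $\mathcal E_k=0$ on the hyperplane $x_0=0$.

On this hyperplane $u=0$ and $I_k=x_k$, and
$$\frac{\partial\Phi_j}{\partial t_n}=\frac{\zeta_j^{2n+1}}{(2n+1)!!\,\varepsilon}.\tag{5.1}$$
For $n\ge1$, this follows by differentiating under the integral and substituting $\varepsilon\,ds=y'd\zeta$. The case $n=0$ then follows from $\mathfrak s\Phi_j=j$.

Let $s_n$ be the $H^2$-component of $t_n$, and put $S(\zeta)=\sum s_n\zeta^{2n+1}/(2n+1)!!$. By (5.1), the exponential factor of $T$ is $\exp\sum_j\beta_j\cdot S(\zeta_j)/\varepsilon$.

**Step 3: the computation on $x_0=0$.** Let $k\ge0$. Derivatives of $T$ and of $\log Z^0$ in the point direction vanish on this hyperplane. For $\gamma\in H^2$ we have
$$\hbar\,\partial_m(\gamma)\log Z^0=(K\cdot\gamma)H_m,\qquad H_m=\hbar\,\frac{\partial f_1}{\partial t_m}(x).$$

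Let $v_k$ be $2^{k+1}$ times the first-order part of $L_k$ with $i=0$. It acts by
$$v_ky=\zeta^{2k+1}y',\qquad v_kS=\zeta^{2k+1}S',\qquad v_k\zeta_j=-\zeta_j^{2k+1}.$$
Put $\nabla=v_k-\zeta^{2k+1}\partial_\zeta$, so that $v_k(G(\zeta_j))=(\nabla G)(\zeta_j)$ for any series $G$. In particular $v_k$ kills $S(\zeta_j)$.

Using $L_kZ^0=0$, $\hbar=-4\varepsilon^2$ and (5.1), we obtain
$$2^{k+1}\mathcal E_k=v_k\log T+\sum_j(K\cdot\beta_j)(a_j+a'_j)-2\sum_{i,j}(\beta_i\cdot\beta_j)\sum_{m+n=k-1}\zeta_i^{2m+1}\zeta_j^{2n+1},\tag{5.2}$$
where
$$a_j=\frac1\varepsilon\sum_{m\ge1}(2m-1)(\eta_{m+k}-\eta_{m-1})\,y_m\zeta_j^{2m+2k-1},\qquad a'_j=\frac1\varepsilon\sum_{m+n=k-1}(2m+1)!!\,H_m\zeta_j^{2n+1}.$$

The terms of (5.2) with $i\ne j$ cancel, because
$$v_k\log\frac{\zeta_i+\zeta_j}{\zeta_i-\zeta_j}=2\sum_{m+n=k-1}\zeta_i^{2m+1}\zeta_j^{2n+1}.$$
It remains to show that
$$v_k\log A_j=a_j+a'_j-2k\zeta_j^{2k}.\tag{5.3}$$

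From $v_ky_{m+k}=(2m-1)y_m$ we get
$$\nabla y^\sharp=\sum_m(2m-1)(\eta_{m+k}-\eta_m)\,y_m\zeta^{2m+2k-1}.$$
Also $\nabla\log(\zeta y')=2k\zeta^{2k}$. Since $y(\zeta_j)=\varepsilon j$, it follows that
$$a_j-2k\zeta_j^{2k}=v_k\Bigl(\frac{y^\sharp(\zeta_j)}\varepsilon-(2j+1)\log\zeta_j-\log y'(\zeta_j)\Bigr).\tag{5.4}$$

Next, by (I3) and the binomial theorem, $H=\sum_m(2m-1)!!\,H_m\zeta^{-2m-1}$ is the polar part of
$$G=-\sum_{g\ge1}\frac{B_{2g}\,\varepsilon^{2g}}{g(2g-1)}\,y^{1-2g}.$$
Since $\nabla G=0$, we have $\nabla[G]_+=[\zeta^{2k+1}H']_+$. Hence
$$a'_j=-v_k\bigl([G]_+(\zeta_j)\bigr)/\varepsilon.\tag{5.5}$$
By the definition of $A_j$, the sum of (5.4) and (5.5) is (5.3). ∎

**Corollary 5.2.** *Theorem C holds for $h=0$.*

*Proof.* The series $Z_{\mathbb P^1,\mathcal O(-1)}$ is the part of $Z_{\mathbb F_1}$ in the classes $dE$. By (I2) and Proposition 5.1, both sides of (1.1) are killed by all the operators $(Z^0)^{-1}L_kZ^0$.

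On functions of $x$ and $s$, this operator is a nonzero multiple of $\partial/\partial x_{k+1}$, plus terms that do not lower the order in $x$. So a solution is determined by its restriction to $x=0$. There the two sides agree by (I1) and (5.1). ∎

## 6. Spin curves and multiple fibres

For an elliptic curve $C$, let $G_C(t;q)$ be its connected descendent potential in positive degrees, with $(-1)^{g-1}\lambda_{g-1}$ inserted.

**Lemma 6.1.** *(a) For the odd spin structure, $\log Z_{C,\mathcal O}=-G_C$.*

*(b) Let $N$ have exact order $m\ge2$, and let $\tilde C\to C$ be the associated cyclic cover. Then*
$$\log Z_{(N,\Omega_N)}=G_C(t;q)-G_{\tilde C}(t;q^m).$$

*Proof.* Suppose $N^m\cong\mathcal O$. Triviality of $f^*N$ is an open and closed condition on $M$. We apply Lemma 2.2 to each part.

Where $f^*N$ is nontrivial, it has no sections. The local class is then $e(R^1\pi_*f^*N)\cap[M]^{\rm vir}$. Since $N$ is torsion, Riemann–Roch gives $e(R^1\pi_*f^*N)=(-1)^{g-1}\lambda_{g-1}$ rationally.

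Where $f^*N$ is trivial, $Y$ is the total space of a torsion line bundle $\ell$ over $M$, and the relative obstruction bundle is $\ell\otimes\mathbb E^\vee$. The cosection is $x^{m-1}f^*\alpha$, where $\alpha$ is a nonzero differential on $C$. The section $f^*\alpha$ of $\mathbb E$ vanishes nowhere, and the map $x\mapsto\bar x^{m-1}$ has degree $1-m$. So the local class is $(1-m)(-1)^{g-1}\lambda_{g-1}\cap[M]^{\rm vir}$.

Taking $N=\mathcal O$ and $m=2$ gives (a). For (b), the space of maps to $\tilde C$ is an étale cover of degree $m$ of the locus where $f^*N$ is trivial, and the virtual classes are compatible. ∎

For a series $Z$ in $t_k\in H^*(C)$, let $Z^\Delta$ be the result of inserting $\exp\sum p_{kl}\tau_{k,l}(\Delta)$ and then setting $t_k=x_k+s_k\,\mathrm{pt}$.

**Lemma 6.2.** *(a) To prove (1.1) for $(C,\theta)$, it suffices to prove it after applying $Z\mapsto Z^\Delta$.*

*(b) There are units $\widetilde W_\lambda\in R$ and elements $a_{k,\lambda}\in R$, independent of $h$, such that*
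$$\Bigl(W_\lambda^{1-h}\exp\sum_{j\in\lambda}\int_C\Phi_j\Bigr)^\Delta=\widetilde W_\lambda^{1-h}\,e^{\,s\cdot a_\lambda}.$$
*The sequences $a_\lambda=(a_{k,\lambda})_k$ are pairwise distinct modulo the maximal ideal of $R$.*

*Proof.* (a) The Taylor coefficients of both sides are linear forms on tensor powers of $H^*(C)$. On the right they are $Sp(2h)$-invariant. On the left they are invariant under the monodromy group of spin curves. This group has finite index in $Sp(2h,\mathbb Z)$, so it is Zariski dense.

An invariant linear form is determined by its values on invariant tensors. By Weyl's first fundamental theorem, these are spanned by products of $1$, $\mathrm{pt}$, and diagonals on disjoint pairs of factors.

(b) Up to the $(1-h)$-th power of a constant, the series in parentheses is $\exp\int_C\Psi$, where
$$\Psi=\sum_{j\in\lambda}\Phi_j(t)+\tfrac12c_1(C)\log\frac{W_\lambda(t)}{W_\lambda(0)}.$$
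By Wick's theorem, the logarithm after inserting diagonals is a sum over connected graphs. The vertices carry derivatives of $\Psi$, and the edges carry diagonals. A graph with $l$ independent loops contributes the integral over $C$ of $c_1(C)^l$ times the product of its vertex series.

The logarithm is therefore $\int_C(\Psi_0(t)+c_1(C)\Psi_1(t))$, with $\Psi_0,\Psi_1$ independent of $h$. This gives the stated form. Modulo the maximal ideal, $a_{k,\lambda}$ is a fixed nonzero multiple of $\sum_{j\in\lambda}j^{2k+1}$. These power sums determine $\lambda$. ∎

**Proof of Theorem C.** Fix $d\geq1$. Let $\mathcal H$ be the free $R$-module on partitions of $d$ into odd parts, with the diagonal pairing given by the weights $\mathfrak z(\mu)$. By Euler's identity, its rank is the number of strict partitions of $d$.

The brackets of Section 4 define a vector of $\mathcal H$ for a target with one relative point, and an operator for a target with two. By Theorem 4.2, gluing is composition. For a target without relative points, the brackets are generated by $\hbar^{d(1-h)}[q^d]Z^\Delta_{C,\theta}$.

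*The tube.* The operator of $\mathbb P^1$ without stationary insertions is idempotent. Modulo the maximal ideal, only maps with $\operatorname{rk}V=0$ contribute, for dimension reasons. These are unions of cyclic covers with equal profiles $\mu$ at both ends. They have $h^0(L)=0$ and $\mathfrak z(\mu)$ automorphisms. So the operator is congruent to the identity, and hence is the identity.

*Diagonalization.* Let $v$ be the vector of $\mathbb P^1$. Let $O_k$ be the operator of $\mathbb P^1$ with the insertion $\tau_k(\mathrm{pt})$. Let $H^+$ and $H^-$ be the operators of the even and odd elliptic curves. The $O_k$ are self-adjoint. By Theorem 4.2 they commute with each other and with $H^\pm$.

Put $\omega_\lambda=\hbar^d\widetilde W_\lambda$. By Corollary 5.2 and Lemma 6.2, every polynomial $P$ satisfies
$$(v,P(O)v)=\sum_{|\lambda|=d}\omega_\lambda P(a_\lambda).$$
Choose polynomials $P_\lambda$ over $R$ with $P_\lambda(a_{\lambda'})=\delta_{\lambda\lambda'}$, and put $e_\lambda=P_\lambda(O)v$. Then
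$$(e_\lambda,e_{\lambda'})=\delta_{\lambda\lambda'}\omega_\lambda,\qquad(O_ke_\lambda,e_{\lambda'})=\delta_{\lambda\lambda'}\omega_\lambda a_{k,\lambda},\qquad(v,e_\lambda)=\omega_\lambda.$$
The $\omega_\lambda$ are units, and the number of the $e_\lambda$ equals the rank of $\mathcal H$. So the $e_\lambda$ form a basis of joint eigenvectors, and $v=\sum e_\lambda$.

The eigenvalue systems are distinct modulo the maximal ideal. So $H^\pm$ are diagonal too, with eigenvalues $H^\pm_\lambda$. Smoothing a chain of $h$ elliptic curves with signs $\sigma_1,\dots,\sigma_h$, capped at both ends, gives
$$\hbar^{d(1-h)}[q^d]Z^\Delta_{C,\theta}=\sum_\lambda\omega_\lambda\,e^{\,s\cdot a_\lambda}\prod_{i=1}^hH_\lambda^{\sigma_i}.\tag{6.1}$$

*The even elliptic curve.* Join two copies of $\mathbb P^1$ at two points. The smoothing is an even elliptic curve. By Theorem 4.2 its series is
$$\operatorname{Tr}e^{\,s\cdot O}=\sum_\lambda e^{\,s\cdot a_\lambda}.$$
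Comparing with (6.1) gives $H_\lambda^+=\omega_\lambda^{-1}$. Since $d$ was arbitrary, Lemma 6.2 gives (1.1) for this curve:
$$Z_{C,\theta}=\prod_{j\ge1}(1+X_j),\qquad X_j=q^j\exp\int_C\Phi_j(t).$$

*The odd elliptic curve.* Lemma 6.1(b) with $m=2$ now says
$$G_C(t;q)-G_{\tilde C}(t;q^2)=\sum_j\log(1+X_j)$$
for every elliptic curve $C$ and every connected étale double cover. These identities determine all the series $G_C$ by induction on the degree. Passing to $\tilde C$ and $q^2$ replaces $X_j$ by $X_j^2$, so the solution is
$$G_C=-\sum_j\log(1-X_j).\tag{6.2}$$
By Lemma 6.1(a), $Z_{C,\mathcal O}=\prod_j(1-X_j)$. Applying Lemma 6.2(b) and comparing with (6.1) gives $H_\lambda^-=(-1)^{\ell(\lambda)}\omega_\lambda^{-1}$.

Substitute these eigenvalues in (6.1). Since parity is additive, Lemma 6.2 gives (1.1) for every spin curve. ∎

Lemma 6.1(b) and (6.2) also compute the germ of a line bundle $N$ of exact order $m$ on an elliptic curve:
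$$Z_{(N,\Omega_N)}=\prod_{j\ge1}\frac{1-X_j^m}{1-X_j}.\tag{6.3}$$

## 7. Proofs of Theorems A and B

**Proof of Theorem A.** Choose a nonzero two-form on the minimal model, with divisor $D$. Both sides of the formula are deformation invariant. So we may assume that $X$ is the blow-up of the minimal model at distinct points outside $D$. The divisor of the two-form on $X$ is then the disjoint union of $D$ and the $E_i$, and $Z_X$ is the product of their contributions.

The right side factors in the same way, because $T_{\boldsymbol\beta+\boldsymbol\beta'}=T_{\boldsymbol\beta}T_{\boldsymbol\beta'}$ whenever all $\beta_i\cdot\beta'_j$ vanish.

Consider a factor $1+(-1)^pe^\gamma$ of the Seiberg–Witten series, with $\gamma^2=h-1$. Sequences with entries in $\{0,\gamma\}$ correspond to strict partitions, and the resulting sum is (1.1) with $[C]=\gamma$. So Theorem C accounts for each $E_i$. Together with Theorem D, it accounts for $D$ when $X$ is of general type. For K3 and abelian surfaces, $D$ is empty.

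It remains to treat properly elliptic surfaces. By Kodaira's canonical bundle formula,
$$D=\pi^*\mathfrak d+\sum_i(m_i-1)F_i,$$
where $\pi$ is the fibration and $\mathfrak d$ is effective of degree $\chi+2g_0-2$. Near a point of $\mathfrak d$ of multiplicity $k$, with local coordinate $v$, write $\Omega=v^k\Omega_0$ and deform it to $(v^k-b)\Omega_0$. The divisor becomes a disjoint union of $\chi+2g_0-2$ smooth reduced fibres and the divisors $(m_i-1)F_i$.

A smooth fibre has trivial normal bundle. By Proposition 3.1(b), Lemma 2.1 and Theorem C, it contributes $\prod_j(1-X_j)$, with $[C]=F$.

Each $F_i$ is a reduced curve of arithmetic genus one with trivial dualizing sheaf. Its normal bundle has exact order $m_i$ [BHPV, III.8 and V.7]. Proposition 3.1(b) deforms its germ to $(N,\Omega_N)$ on an elliptic curve, with $N^{m_i}$ trivial.

The order of $N$ is still $m_i$. Otherwise, by semicontinuity, a smaller positive power of the original normal bundle would have a nonzero section, and being torsion it would be trivial. So $F_i$ contributes (6.3), with $[C]=F_i$.

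The contribution of $D$ is therefore
$$\prod_{j\ge1}S\Big|_{e^\beta\,\mapsto\,q^{j\beta}\exp\int_\beta\Phi_j},$$
with $S$ as in §1.2. All intersection numbers among the classes $F,F_i$ vanish, so this is the required sum. ∎

**Proof of Theorem B.** Every class with $SW(\beta)\ne0$ is algebraic and satisfies $\beta^2=K\cdot\beta$, as the list in §1.2 shows. By Proposition 5.1, each term of Theorem A, multiplied by $Z_X^0$, is killed by every $L_k$. ∎

## References

- **[ABDKS]** A. Alexandrov, B. Bychkov, P. Dunin-Barkowski, M. Kazarian, S. Shadrin, *A new spin on polynomial relations among kappa classes*, arXiv preprint (2025).
- **[ABPZ]** H. Argüz, P. Bousseau, R. Pandharipande, D. Zvonkine, *Gromov–Witten theory of complete intersections via nodal invariants*, J. Topol. 16 (2023).
- **[AF]** D. Abramovich, B. Fantechi, *Orbifold techniques in degeneration formulas*, arXiv:1103.5132.
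- **[BHPV]** W. Barth, K. Hulek, C. Peters, A. Van de Ven, *Compact complex surfaces*, 2nd ed., Springer (2004).
- **[CGT]** T. Coates, A. Givental, H.-H. Tseng, *Virasoro constraints for toric bundles*, Forum Math. Pi 12 (2024).
- **[FM]** R. Friedman, J. Morgan, *Obstruction bundles, semiregularity, and Seiberg–Witten invariants*, Comm. Anal. Geom. 7 (1999).
- **[Ge]** E. Getzler, *The Virasoro conjecture for Gromov–Witten invariants*, Contemp. Math. 241 (1999).
- **[Gi]** A. Givental, *Gromov–Witten invariants and quantization of quadratic Hamiltonians*, Mosc. Math. J. 1 (2001).
- **[GKLS]** A. Giacchetto, R. Kramer, D. Lewański, A. Sauvaget, *The spin Gromov–Witten/Hurwitz correspondence for $\mathbb P^1$*, arXiv:2208.03259.
- **[GP]** E. Getzler, R. Pandharipande, *Virasoro constraints and the Chern classes of the Hodge bundle*, Nuclear Phys. B 530 (1998).
- **[Gu]** S. Gunningham, *Spin Hurwitz numbers and topological quantum field theory*, Geom. Topol. 20 (2016).
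- **[GWY]** S. Guo, L. Wu, L. You, *Virasoro operators for relative Gromov–Witten theory*, arXiv:2611.30566.
- **[KKP]** B. Kim, A. Kresch, T. Pantev, *Functoriality in intersection theory and a conjecture of Cox, Katz, and Lee*, J. Pure Appl. Algebra 179 (2003).
- **[KL1]** Y.-H. Kiem, J. Li, *Gromov–Witten invariants of varieties with holomorphic 2-forms*, arXiv:0707.2986.
- **[KL2]** Y.-H. Kiem, J. Li, *Localizing virtual cycles by cosections*, J. Amer. Math. Soc. 26 (2013).
- **[L1]** J. Lee, *Sum formulas for local Gromov–Witten invariants of spin curves*, arXiv:1205.1487.
- **[L2]** J. Lee, *A square root of Hurwitz numbers*, Manuscripta Math. 162 (2020).
- **[Li]** J. Li, *A degeneration formula of GW-invariants*, J. Differential Geom. 60 (2002).
- **[LP1]** J. Lee, T. Parker, *A structure theorem for the Gromov–Witten invariants of Kähler surfaces*, J. Differential Geom. 77 (2007).
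- **[LP2]** J. Lee, T. Parker, *An obstruction bundle relating Gromov–Witten invariants of curves and Kähler surfaces*, arXiv:0909.3610.
- **[LP3]** J. Lee, T. Parker, *Spin Hurwitz numbers and the Gromov–Witten invariants of Kähler surfaces*, Comm. Anal. Geom. 21 (2013).
- **[Ma]** C. Manolache, *Virtual pull-backs*, J. Algebraic Geom. 21 (2012).
- **[MP]** D. Maulik, R. Pandharipande, *New calculations in Gromov–Witten theory*, arXiv:math/0601395.
- **[Mu]** D. Mumford, *Theta characteristics of an algebraic curve*, Ann. Sci. École Norm. Sup. 4 (1971).
- **[Na]** M. Namba, *On maximal families of compact complex submanifolds of complex manifolds*, Tôhoku Math. J. 24 (1972).
- **[OP]** A. Okounkov, R. Pandharipande, *Virasoro constraints for target curves*, Invent. Math. 163 (2006).
- **[P]** J. Pardon, *Universally counting curves in Calabi–Yau threefolds*, arXiv:2308.02948.
- **[PV]** A. Polishchuk, A. Vaintrob, *Algebraic construction of Witten's top Chern class*, Contemp. Math. 276 (2001).
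- **[T]** C. Teleman, *The structure of 2D semi-simple field theories*, Invent. Math. 188 (2012).
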